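\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\adj}{\operatorname{adj}}

\title{Simultaneous Dixmier Averaging with\\ Logarithmically Many Unitaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By the solution of the Kadison--Singer problem, every operator on $\ell^2$ can be
brought close to its diagonal by averaging finitely many of its conjugates under
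diagonal unitaries. We determine how the number of unitaries grows when $k$
operators have to be averaged at once. Pavings give a bound that is linear in
$k$, and cannot do better. We show that for any zero diagonal Hermitian
contractions $A^{(1)},\ldots,A^{(k)}\in M_n(\C)$ and any $r$, there are diagonal
sign matrices $U_1,\ldots,U_r$ such that
\[
\Big\|\frac1r\sum_{l=1}^r U_lA^{(j)}U_l\Big\|\le 9\sqrt{\frac{\log(2k)}{r}},\qquad j\in[k].
\]
So $O(\epsilon^{-2}\log 2k)$ unitaries achieve error $\epsilon$ in every
dimension. This is the correct order in each of $k$ and $\epsilon$, and it is
jointly optimal up to a factor $\log(1/\epsilon)$. The proof rests on a version
of the Marcus--Spielman--Srivastava theorem for $k$ systems of random vectors, in
which the bound $1+\sqrt\delta$ becomes $1+\sqrt\delta+\sqrt{2\log k}$.
\end{abstract}

\section{Introduction}

The relative Dixmier property of the diagonal says that for every bounded operator
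$A$ on $\ell^2=\ell^2(\mathbb N)$ and every $\epsilon>0$ there is an {\em average}
\begin{equation}\label{eq:average}
\Phi(A)=\sum_{l=1}^r p_l\,U_lAU_l^*,\qquad p_l\ge0,\quad \sum_l p_l=1,
\end{equation}
with diagonal unitaries $U_l$, that lies within $\epsilon\|A\|$ of the diagonal
$\Delta(A)$ of $A$. This property is equivalent to a positive solution of the
Kadison--Singer problem \cite{And79,BHKW88}, so it holds by the theorem of Marcus,
Spielman and Srivastava \cite{MSS15}. Its quantitative content is the number $r$ of
unitaries. The analogous invariants of a subfactor are the Dixmier averaging numbers
of Popa \cite{Pop22}. Let $D(k,\epsilon)$ be the least $r$ such that, for every $n$,
any $k$ zero diagonal Hermitian contractions in $M_n(\C)$ admit a common average
\eqref{eq:average} that takes each of them to norm at most $\epsilon$.

There are two known ways to produce such an average. Independent random signs work
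when $r$ is of order $\epsilon^{-2}\log(2kn)$, by matrix concentration \cite{Tro12},
but this depends on $n$. The other way is to pave. If $X_1,\ldots,X_r$ partition
$[n]$ and $U=\sum_a e^{2\pi\sqrt{-1}\,a/r}P_{X_a}$, then
\[
\sum_{a=1}^r P_{X_a}AP_{X_a}=\frac1r\sum_{l=1}^r U^lAU^{-l}.
\]
Popa and Vaes \cite{PV15} raised the question of how the number of blocks depends on
$k$, and showed that it is at least linear. Ravichandran and Srivastava \cite{RS17}
proved that $O(k\epsilon^{-2})$ blocks suffice and that this is sharp. Hence
$D(k,\epsilon)=O(k\epsilon^{-2})$, which is the best dimension-free bound that we know
of, and no argument that produces a single paving can improve it. We have not seen the
corresponding question for general averages stated in print. Its answer turns out to
be very different. Call a diagonal matrix with diagonal entries $\pm1$ a {\em sign
matrix}. All logarithms are natural unless a base is shown.

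\begin{theorem}\label{thm:main}
Let $A^{(1)},\ldots,A^{(k)}\in M_n(\C)$ be zero diagonal Hermitian contractions and
let $r\ge1$. There are sign matrices $U_1,\ldots,U_r$ such that
\[
\Big\|\frac1r\sum_{l=1}^r U_lA^{(j)}U_l\Big\|\le 9\sqrt{\frac{\log(2k)}{r}},\qquad j\in[k].
\]
In particular, $D(k,\epsilon)\le\lceil 81\,\epsilon^{-2}\log(2k)\rceil$.
\end{theorem}

The dependence on the number of matrices thus drops from linear to logarithmic. In
the last section we check, using arguments of Casazza et al.\ \cite{CEKP07} and of
Alon \cite{Alo09}, that for $\epsilon\le1/4$,
\[
D(k,\epsilon)\ge \epsilon^{-2}\max\Big\{1,\ \frac{\log(2k)}{25\log(1/\epsilon)}\Big\}.
\]
So $D(k,\epsilon)$ has order $\log 2k$ for each fixed $\epsilon\le 1/4$, and order
$\epsilon^{-2}$ for each fixed $k$. We do not close the remaining factor
$\log(1/\epsilon)$, which is already present in the classical problem of packing
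nearly orthogonal vectors.

Neither self-adjointness nor finiteness is essential. One choice of signs serves a
whole sequence of operators.

\begin{theorem}\label{thm:sequence}
Let $A^{(1)},A^{(2)},\ldots$ be bounded operators on $\ell^2$ and let $r\ge1$. There
are diagonal operators $U_1,\ldots,U_r$ with diagonal entries $\pm1$ such that
\[
\Big\|\frac1r\sum_{l=1}^r U_lA^{(j)}U_l-\Delta(A^{(j)})\Big\|
\le 56\sqrt{\frac{\log(j+1)}{r}}\;\|A^{(j)}\|,\qquad j\ge1 .
\]
\end{theorem}

It follows that $O(d\epsilon^{-2})$ unitaries approximate the map $\Delta$ within
$\epsilon$ on any $d$-dimensional space of operators. We prove this, together with a
bound for arbitrary sets of operators, in Section \ref{sec:sets}.

\subsubsection*{Several Systems of Random Vectors}
The main theorem of \cite{MSS15} concerns independent random vectors $\xi_i$ with
$\sum_i\E\xi_i\xi_i^*=I$ and $\E\|\xi_i\|^2\le\delta$. It provides an outcome with
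$\|\sum_i\xi_i\xi_i^*\|^{1/2}\le1+\sqrt\delta$. Suppose that $k$ such systems are
driven by the same randomness. The higher rank theorem of Cohen \cite{Coh16} and
Br\"and\'en \cite{Bra18}, applied to their direct sum, gives the common bound
$1+\sqrt{k\delta}$. We show that when the vectors are linear images of random sign
vectors, the loss is additive and logarithmic.

\begin{theorem}\label{thm:vectors}
Let $J$ be finite or countable. For $i\in[n]$ and $j\in J$, let $V_{ij}$ be a complex
$N_j\times r$ matrix. Suppose that $\delta_j,s_j>0$ satisfy
\[
\sum_{i}V_{ij}V_{ij}^*\preceq I,\qquad \Tr(V_{ij}V_{ij}^*)\le\delta_j,\qquad
\theta_i:=\sum_{j:\,V_{ij}\ne0}e^{-s_j^2/2}\le1
\]
for all $i$ and $j$. Then there are $w_1,\ldots,w_n\in\{\pm1\}^r$ such that
\[
\Big\|\sum_{i=1}^n (V_{ij}w_i)(V_{ij}w_i)^*\Big\|^{1/2}\le 1+\sqrt{\delta_j}+s_j,\qquad j\in J.
\]
The proportion of choices of $w_1,\ldots,w_n$ with this property is at least
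$\prod_i(1-\theta_i)$.
\end{theorem}

For $k\ge2$ systems one may take $s_j=\sqrt{2\log k}$. The term $\sqrt{\delta_j}$
keeps the coefficient one, and this is what averaging requires: in our application
$\delta_j=r/2$, and that term accounts exactly for the diagonal.

A logarithmic loss also appears in the recent higher rank Kadison--Singer theorems of
Song and Yue \cite{SY26}, Kathuria \cite{Kat26} and Bansal \cite{Ban26}. These show
that positive semidefinite matrices of rank at most $k$ and norm at most $\delta$ that
sum to $I$ have a signed sum of norm $O(\sqrt{\delta\log 2k})$. They concern
expressions that are linear in the signs, and are informative when $\delta$ is small.
An average of conjugates is quadratic in the signs and corresponds to large $\delta$.
We do not know how to derive Theorem \ref{thm:main} from them.

\subsubsection*{Techniques and Organization}
The method of interlacing families fixes the random vectors one at a time, and keeps
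the largest root of an expected characteristic polynomial below a threshold. At each
step it guarantees one good value of the current vector. For $k$ systems this is not
enough, because the good values may all be different. In \cite{RS17} the $k$ matrices
are merged into one polynomial, whose largest root controls each of them up to a
factor $k$. We keep $k$ separate polynomials, and arrange that {\em almost every}
value is good for each one. This takes three observations.
\begin{enumerate}
\item[(I)] The values of the current vector that keep the largest root below the
threshold form an ellipsoid, and this ellipsoid shrinks when a positive semidefinite
matrix is added.
\item[(II)] Suppose that each undecided vector $Vw$ is represented by the deterministic
reserve $tVV^*$ together with a random vector of covariance $cVV^*$, where $c>1$.
When the reserve is released, the ellipsoid is large enough to contain $Vw$ with
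probability exponentially close to one.
\item[(III)] The reserves raise the initial largest root by at most $t$, whatever the
number of vectors and the dimension.
\end{enumerate}
A union bound over the $k$ systems, taken at each step separately, then finds a value
that suits all of them.

The quadratic form in (I) is a matrix form of the barrier function of \cite{MSS15}, and
thresholds for rank one updates are also used by Sra \cite{Sra26} for mixed
determinants. Setting aside a positive semidefinite budget for the undecided variables
is a feature of the algorithmic proofs in \cite{EJ26,Ban26}. The new step is (II),
which turns such a budget into a tail bound inside the interlacing argument.

We prove (I) in Section \ref{sec:ellipsoid}. Section \ref{sec:joint} contains (II),
(III) and the proof of Theorem \ref{thm:vectors}. Theorems \ref{thm:main} and
\ref{thm:sequence} are deduced in Section \ref{sec:averaging}.

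\section{Preliminaries}

\subsubsection*{Averages and Schur Products}
Given $w_1,\ldots,w_n\in\{\pm1\}^r$, put
$U_l=\operatorname{diag}(w_1(l),\ldots,w_n(l))$ and
\[
\Phi_w(A):=\frac1r\sum_{l=1}^rU_lAU_l .
\]
The $(a,b)$ entry of $\Phi_w(A)$ is $A_{ab}\langle w_a,w_b\rangle/r$. More generally,
an average \eqref{eq:average} on $M_n(\C)$ is the entrywise product
$\Phi(A)=G\circ A$ with a positive semidefinite matrix $G$ that has unit diagonal and
rank at most $r$. Every average fixes the diagonal matrices and does not increase the
operator norm.

\subsubsection*{Stability and Mixed Characteristic Polynomials}
A polynomial with real coefficients is {\em real stable} if it does not vanish when
all of its variables lie in the open upper half plane. In one variable this means that
it is real-rooted. We need three standard facts, for which see \cite{MSS15}. If $M$ is
Hermitian and the $C_i$ are positive semidefinite, then $\det(xI-M+\sum_iz_iC_i)$ is
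real stable. The operators $1-\partial_{z_i}$ preserve real stability. Setting a
variable to zero gives a real stable polynomial or the zero polynomial.

\begin{definition}\label{def:mu}
Let $M\in M_N(\C)$ be Hermitian, and let $\bC=(C_1,\ldots,C_m)$ be a possibly empty
tuple of positive semidefinite $N\times N$ matrices. Define
\[
\mu[M;\bC](x):=\prod_{i=1}^m(1-\partial_{z_i})\det\Big(xI-M+\sum_{i=1}^mz_iC_i\Big)\Big|_{z=0}.
\]
This polynomial is monic of degree $N$ and real-rooted. We write $\lambda[M;\bC]$ for
its largest root.
\end{definition}

For $M=0$ this is the mixed characteristic polynomial of \cite{MSS15}, and for empty
$\bC$ it is the characteristic polynomial of $M$. Let $\xi_1,\ldots,\xi_m$ be
independent, finitely supported random vectors with $\E\xi_i\xi_i^*=C_i$. Every square
matrix $Y$ satisfies $\det(Y-vv^*)=\det Y-v^*\adj(Y)v$, so
\[
\E\det(Y-\xi_i\xi_i^*)=\det Y-\Tr(C_i\adj Y)=(1-\partial_z)\det(Y+zC_i)\big|_{z=0}.
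\]
Applying this for each $i$ gives
$\mu[M;\bC](x)=\E\det(xI-M-\sum_i\xi_i\xi_i^*)$. In particular,
\begin{equation}\label{eq:scaling}
\lambda[tI;\,cC_1,\ldots,cC_m]=t+c\,\lambda[0;\bC],\qquad t\in\R,\ c>0 .
\end{equation}

\begin{definition}\label{def:R}
With the same notation, define the matrix-valued rational function
\[
R[M;\bC](x):=\frac{\E\adj\big(xI-M-\sum_i\xi_i\xi_i^*\big)}{\mu[M;\bC](x)} .
\]
\end{definition}

It vanishes at infinity, and it is Hermitian at every real $x$ that is not a root of
the denominator. The same determinant identity shows that for every vector $v$ and
every positive semidefinite $C$,
\begin{align}
\mu[M+vv^*;\bC](x)&=\mu[M;\bC](x)\,\big(1-v^*R[M;\bC](x)\,v\big),\label{eq:rankone}\\
\mu[M;\bC,C](x)&=\mu[M;\bC](x)\,\big(1-\Tr(C\,R[M;\bC](x))\big).\label{eq:append}
\end{align}
Thus adding $vv^*$ to $M$ has the same effect as appending $vv^*$ to $\bC$, and
appending a zero matrix has no effect. The only deep result that we use is the
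following root bound.

\begin{theorem}[Theorem 5.1 in \cite{MSS15}]\label{thm:mss}
If $C_1,\ldots,C_m$ are positive semidefinite, $\sum_iC_i=I$ and $\Tr(C_i)\le\delta$
for all $i$, then $\lambda[0;\bC]\le(1+\sqrt\delta)^2$.
\end{theorem}

\section{The Ellipsoid of Admissible Vectors}\label{sec:ellipsoid}

Although $R[M;\bC]$ is a quotient of two expectations, it behaves like a resolvent
with respect to rank one updates.

\begin{proposition}\label{prop:test}
Let $C$ be positive semidefinite and let $v$ be a vector.
\begin{enumerate}
\item[(a)] We have $\lambda[M;\bC,C]\ge\lambda[M;\bC]$ and
$\lambda[M+vv^*;\bC]\ge\lambda[M;\bC]$.
\item[(b)] If $x>\lambda[M;\bC]$, then $R=R[M;\bC](x)$ is positive semidefinite, and
\[
\lambda[M;\bC,C]<x\iff\Tr(CR)<1,\qquad
\lambda[M+vv^*;\bC]<x\iff v^*Rv<1 .
\]
\end{enumerate}
\end{proposition}

We first record the interlacing that lies behind it.

\begin{lemma}\label{lem:poles}
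For every positive semidefinite $C$ there are numbers $a_\rho\ge0$, indexed by the
distinct roots $\rho$ of $\mu[M;\bC]$, such that
\[
\Tr\big(C\,R[M;\bC](x)\big)=\sum_\rho\frac{a_\rho}{x-\rho}.
\]
\end{lemma}
\begin{proof}
By linearity we may take $C=vv^*$. Put $f(x)=v^*R[M;\bC](x)v$. By \eqref{eq:rankone},
\[
\mu[M;\bC](x)\,(1+yf(x))=\prod_{i}(1-\partial_{z_i})
\det\Big(xI-M+yvv^*+\sum_iz_iC_i\Big)\Big|_{z=0}
\]
for $y\le0$, and hence identically in $y$. The right hand side is a nonzero real
stable polynomial in $(x,y)$. If $\operatorname{Im}x>0$ and $f(x)\ne0$, it vanishes at
$y=-1/f(x)$, which therefore cannot lie in the open upper half plane. Hence
$\operatorname{Im}f(x)\le0$ whenever $\operatorname{Im}x>0$.

The function $f$ is a real rational function that vanishes at infinity, and its poles
are among the real numbers $\rho$. Near a pole it is asymptotic to $a(x-\rho)^{-h}$
for some real $a\neq0$ and some $h\ge1$. The sign condition on the upper half plane
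forces $h=1$ and $a>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:test}]
The statements about $v$ are the case $C=vv^*$. Write $\lambda=\lambda[M;\bC]$ and
$f(y)=\Tr(C\,R[M;\bC](y))$. By Lemma \ref{lem:poles}, on $(\lambda,\infty)$ the
function $f$ is continuous, nonnegative and nonincreasing, and it tends to zero. By
\eqref{eq:append}, the roots of $\mu[M;\bC,C]$ in this interval are the solutions of
$f(y)=1$. There is a solution in $[x,\infty)$ exactly when $f(x)\ge1$. This proves the
equivalence in (b), and $R\succeq0$ because $f(x)\ge0$ for every $C$.

For (a), suppose first that $a_\lambda>0$. Then $f(y)\to\infty$ as $y\downarrow\lambda$,
so $f(y)=1$ for some $y>\lambda$. If $a_\lambda=0$, then $f$ is regular at $\lambda$, and
\eqref{eq:append} shows that $\lambda$ itself is a root of $\mu[M;\bC,C]$.
\end{proof}

\begin{corollary}\label{cor:monotone}
If $M\preceq M'$, then $\lambda[M;\bC]\le\lambda[M';\bC]$. If moreover
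$x>\lambda[M';\bC]$, then $R[M;\bC](x)\preceq R[M';\bC](x)$.
\end{corollary}
\begin{proof}
For the first assertion, write $M'-M$ as a sum of matrices $vv^*$ and apply
Proposition \ref{prop:test}(a) repeatedly. For the second, suppose that
$v^*R[M';\bC](x)v<1$. Then
\[
\lambda[M+vv^*;\bC]\le\lambda[M'+vv^*;\bC]<x,
\]
so $v^*R[M;\bC](x)v<1$. Both quadratic forms are nonnegative, so the inequality
between them follows by rescaling $v$.
\end{proof}

\section{Joint Interlacing}\label{sec:joint}

In this section we prove Theorem \ref{thm:vectors}. We begin with a single step for a
single system: after a reserve has been released, almost every sign vector is
admissible.

\begin{proposition}\label{prop:step}
Let $V$ be a complex $N\times r$ matrix, let $t>0$ and $c>1$, and suppose that
\[
\lambda[M+tVV^*;\ \bC,\ cVV^*]<x .
\]
If $w$ is uniformly distributed on $\{\pm1\}^r$, then
\[
\P\Big(\lambda[M+(Vw)(Vw)^*;\bC]\ge x\Big)<\exp\Big(-\frac t2\Big(1-\frac1c\Big)\Big).
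\]
\end{proposition}
\begin{proof}
By Proposition \ref{prop:test}(a) and Corollary \ref{cor:monotone},
\[
\lambda[M;\bC]\le\lambda[M+tVV^*;\bC]<x .
\]
Put $R=R[M;\bC](x)$ and $R'=R[M+tVV^*;\bC](x)$. By Proposition \ref{prop:test}(b), the
hypothesis gives
\begin{equation}\label{eq:trace}
\Tr(VV^*R')<1/c .
\end{equation}
Let $B$ be the entrywise real part of $V^*RV$. It is real symmetric and positive
semidefinite, and $(Vu)^*R(Vu)=u^TBu$ for every $u\in\R^r$. By Proposition
\ref{prop:test}(b) again, the event that we have to estimate is $w^TBw\ge1$.

Let $u_1,\ldots,u_r\in\R^r$ be an orthonormal eigenbasis of $B$, with eigenvalues
$\beta_1,\ldots,\beta_r$, and put $v_a=Vu_a$. Then
\[
VV^*=\sum_av_av_a^*,\qquad v_a^*Rv_a=\beta_a .
\]
Fix $a$ and let $M_a=M+tv_av_a^*$. Since $M_a\preceq M+tVV^*$, Corollary
\ref{cor:monotone} shows that $\lambda[M_a;\bC]<x$ and that $R_a:=R[M_a;\bC](x)$
satisfies $R_a\preceq R'$. The first of these facts means that $t\beta_a<1$.

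We now compute $\mu[M_a+v_av_a^*;\bC](x)$ from \eqref{eq:rankone}, once as a single
update of $M$ and once as two successive updates. After dividing by $\mu[M;\bC](x)$,
this gives
\[
1-(t+1)\beta_a=(1-t\beta_a)(1-v_a^*R_av_a),
\]
that is, $v_a^*R_av_a=\beta_a/(1-t\beta_a)$. Summing over $a$ and using
\eqref{eq:trace}, we obtain
\begin{equation}\label{eq:key}
\sum_{a=1}^r\frac{\beta_a}{1-t\beta_a}\le\sum_{a=1}^rv_a^*R'v_a<\frac1c .
\end{equation}

Inequality \eqref{eq:key} controls the exponential moment of $w^TBw$. We use the
standard Gaussian linearization, as in \cite{HKZ12}. Let $g$ be a standard Gaussian
vector in $\R^r$, independent of $w$. Since
$\E e^{\langle y,w\rangle}\le e^{\|y\|^2/2}$ for all $y\in\R^r$,
\[
\E\,e^{t\,w^TBw/2}=\E\,e^{\sqrt t\,\langle B^{1/2}g,\,w\rangle}
\le\E\,e^{t\,g^TBg/2}=\prod_{a=1}^r(1-t\beta_a)^{-1/2}.
\]
We have $-\log(1-y)\le y/(1-y)$ for $0\le y<1$, so by \eqref{eq:key} the product is
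less than $e^{t/(2c)}$. Markov's inequality now gives
$\P(w^TBw\ge1)<e^{t/(2c)-t/2}$.
\end{proof}

Next we bound the largest root at the start, when every reserve is in place.

\begin{lemma}\label{lem:start}
Let $C_1,\ldots,C_n$ be positive semidefinite, with $\sum_iC_i\preceq I$ and
$\Tr(C_i)\le\delta$ for some $\delta>0$. Then for all $t,c>0$,
\[
\lambda\Big[t\sum_iC_i;\ cC_1,\ldots,cC_n\Big]\le t+c\,(1+\sqrt\delta)^2 .
\]
\end{lemma}
\begin{proof}
By Corollary \ref{cor:monotone} and \eqref{eq:scaling}, the left hand side is at most
$t+c\,\lambda[0;C_1,\ldots,C_n]$. Split $I-\sum_iC_i$ into finitely many positive
semidefinite matrices of trace at most $\delta$, and append them to the tuple. By
Proposition \ref{prop:test}(a) this does not decrease the largest root, and Theorem
\ref{thm:mss} applies to the longer tuple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vectors}]
For $j\in J$ put
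\[
m_j=1+\sqrt{\delta_j},\qquad c_j=1+\frac{s_j}{m_j},\qquad t_j=s_j(m_j+s_j).
\]
These are chosen so that
\begin{equation}\label{eq:parameters}
t_j\Big(1-\frac1{c_j}\Big)=s_j^2,\qquad t_j+c_jm_j^2=(m_j+s_j)^2 .
\end{equation}
Fix $\eta>0$ and let $x_j=(m_j+s_j)^2+\eta$. Write $C_{ij}=V_{ij}V_{ij}^*$. For
$0\le i\le n$ and a sequence $w_1,\ldots,w_i$ of sign vectors, define
\[
M_{ij}=\sum_{h\le i}(V_{hj}w_h)(V_{hj}w_h)^*+t_j\sum_{h>i}C_{hj},\qquad
\bC_{ij}=(c_jC_{hj})_{h>i}.
\]
Call the sequence {\em good} if $\lambda[M_{ij};\bC_{ij}]<x_j$ for every $j\in J$. The
empty sequence is good, by Lemma \ref{lem:start} and \eqref{eq:parameters}.

Suppose that $w_1,\ldots,w_{i-1}$ is good, and choose $w_i$ uniformly at random. If
$V_{ij}=0$, the polynomial of system $j$ does not change. Otherwise we apply
Proposition \ref{prop:step} with
\[
V=V_{ij},\qquad M=M_{i-1,j}-t_jC_{ij},\qquad \bC=\bC_{ij},\qquad (t,c,x)=(t_j,c_j,x_j).
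\]
Its hypothesis is precisely $\lambda[M_{i-1,j};\bC_{i-1,j}]<x_j$. By
\eqref{eq:parameters}, its conclusion is
\[
\P\big(\lambda[M_{ij};\bC_{ij}]\ge x_j\big)<e^{-s_j^2/2}.
\]
By the union bound over $j$, the longer sequence fails to be good with probability at
most $\theta_i$. This probability is less than one, since the estimates being summed
are strict.

By induction, good sequences of length $n$ exist, and their proportion is at least
$\prod_i(1-\theta_i)$. The tuple $\bC_{nj}$ is empty, so for such a sequence
\[
\Big\|\sum_{i=1}^n(V_{ij}w_i)(V_{ij}w_i)^*\Big\|<(1+\sqrt{\delta_j}+s_j)^2+\eta,\qquad j\in J .
\]
The finite set of sequences that satisfy these inequalities decreases as
$\eta\downarrow0$, so it is eventually constant. This proves the theorem.
\end{proof}

\section{Joint Averaging}\label{sec:averaging}

We first control largest eigenvalues. As in the passage to pavings in \cite{MSS15}
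and \cite{RS17}, we shift each matrix by the identity and view it as a Gram matrix.

\begin{proposition}\label{prop:onesided}
Let $(A^{(j)})_{j\in J}$ be a finite or countable family of zero diagonal Hermitian
contractions in $M_n(\C)$, and let $s_j>0$ satisfy $\sum_je^{-s_j^2/2}\le1$. For every
$r\ge1$ there are $w_1,\ldots,w_n\in\{\pm1\}^r$ such that
\[
\lambda_{max}\big(\Phi_w(A^{(j)})\big)\le(2+\sqrt2)\,\frac{1+s_j}{\sqrt r},\qquad j\in J .
\]
\end{proposition}
\begin{proof}
Let $b_{1j},\ldots,b_{nj}$ be the columns of $(I+A^{(j)})^{1/2}$. They are unit vectors
with Gram matrix $I+A^{(j)}$, and $\sum_ib_{ij}b_{ij}^*=I+A^{(j)}\preceq2I$. Define the
$nr\times r$ matrices
\[
V_{ij}=\frac1{\sqrt2}\,b_{ij}\otimes I_r .
\]
Then $\sum_iV_{ij}V_{ij}^*\preceq I$ and $\Tr(V_{ij}V_{ij}^*)=r/2$. Choose
$w_1,\ldots,w_n$ by Theorem \ref{thm:vectors}, with $\delta_j=r/2$.

The vectors $V_{ij}w_i=b_{ij}\otimes w_i/\sqrt2$, for $i\in[n]$, have Gram matrix
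$\frac r2\big(I+\Phi_w(A^{(j)})\big)$. The norm of a Gram matrix equals the norm of the
sum of the corresponding outer products. Hence
\[
1+\lambda_{max}\big(\Phi_w(A^{(j)})\big)\le\frac2r\Big(1+\sqrt{r/2}+s_j\Big)^2=(1+\tau_j)^2,
\qquad \tau_j:=\frac{\sqrt2\,(1+s_j)}{\sqrt r}.
\]
If $\tau_j\le\sqrt2-1$, then $2\tau_j+\tau_j^2\le(1+\sqrt2)\tau_j$. Otherwise
$(1+\sqrt2)\tau_j>1\ge\|\Phi_w(A^{(j)})\|$. In both cases the largest eigenvalue is at
most $(1+\sqrt2)\tau_j$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:onesided} to the $2k$ matrices $\pm A^{(j)}$, with every
$s_j$ equal to $\sqrt{2\log(2k)}$. Since $\log(2k)\ge\log2$,
\[
\|\Phi_w(A^{(j)})\|\le(2+\sqrt2)\Big(\frac1{\sqrt{\log2}}+\sqrt2\Big)\sqrt{\frac{\log(2k)}r}
\le9\sqrt{\frac{\log(2k)}r},
\]
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sequence}]
We may assume that every $A^{(j)}$ is a contraction. Suppose first that these are
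$n\times n$ matrices. Since $\|A^{(j)}-\Delta(A^{(j)})\|\le2$, we can write
\[
A^{(j)}-\Delta(A^{(j)})=2H^{(j)}+2\sqrt{-1}\,K^{(j)}
\]
with zero diagonal Hermitian contractions $H^{(j)}$ and $K^{(j)}$. Give each of the
four matrices $\pm H^{(j)},\pm K^{(j)}$ the parameter
\[
s_j=\sqrt{2\log\big(4j(j+1)\big)}\le\sqrt{8\log(j+1)} .
\]
Then $\sum_{j\ge1}4e^{-s_j^2/2}=\sum_{j\ge1}\frac1{j(j+1)}=1$. As $\Phi_w$ fixes diagonal
matrices, Proposition \ref{prop:onesided} gives
\[
\|\Phi_w(A^{(j)})-\Delta(A^{(j)})\|
\le4(2+\sqrt2)\Big(\frac1{\sqrt{\log2}}+\sqrt8\Big)\sqrt{\frac{\log(j+1)}r}
\le56\sqrt{\frac{\log(j+1)}r}.
\]

For operators on $\ell^2$, apply this to their compressions to the first $n$
coordinates, for each $n$. Pass to a subsequence along which each $w_i$ is eventually
constant. Compression to a set of coordinates commutes with averaging, so the limiting
signs satisfy the bound on every finite compression. The norm of an operator is the
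supremum of the norms of these compressions.
\end{proof}

\section{Averaging a Set of Operators}\label{sec:sets}

The growth $\sqrt{\log(j+1)}$ in Theorem \ref{thm:sequence} is the one that is needed
for Talagrand's generic chaining \cite{Tal14}. For a set $T$ of bounded operators on
$\ell^2$, let
\[
\gamma(T):=\inf\ \sup_{A\in T}\ \sum_{m\ge0}2^{m/2}\operatorname{dist}(A,T_m).
\]
Here distances are taken in the operator norm, and the infimum runs over sequences of
nonempty sets of operators with $T_0=\{0\}$ and $|T_m|\le2^{2^m}$. Up to universal
constants, this is the $\gamma_2$ functional of $T\cup\{0\}$.

\begin{corollary}\label{cor:sets}
Let $r\ge1$. In each of the following statements, $\Phi$ is the uniform average of the
conjugations by $r$ diagonal operators with diagonal entries $\pm1$.
\begin{enumerate}
\item[(a)] For every $d$-dimensional complex space $E$ of bounded operators on $\ell^2$,
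there is a $\Phi$ with $\|\Phi(A)-\Delta(A)\|\le203\sqrt{d/r}\,\|A\|$ for all $A\in E$.
\item[(b)] For every set $T$ with $\gamma(T)<\infty$, there is a $\Phi$ with
$\|\Phi(A)-\Delta(A)\|\le300\,\gamma(T)/\sqrt r$ for all $A\in T$.
\end{enumerate}
\end{corollary}
\begin{proof}
Write $\Psi=\Phi-\Delta$, which is a bounded linear map. For (a), the unit sphere of
$E$ has a $\frac12$-net of at most $25^d$ points, and the norm of $\Psi$ on $E$ is at
most twice its maximum over the net. Theorem \ref{thm:sequence}, applied to the net,
gives the bound $112\sqrt{d\log(26)/r}\le203\sqrt{d/r}$.

For (b), we may assume $\gamma(T)>0$, since otherwise $T\subseteq\{0\}$. Choose sets
$T_m$ for which the supremum is at most $1.1\,\gamma(T)$. List the elements of the
difference sets $T_1-T_0,\ T_2-T_1,\ldots$ in this order. The set $T_m-T_{m-1}$ has at
most $2^{2^{m+1}}$ elements, so they receive indices $j$ with $\log(j+1)\le2^{m+2}$.
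Apply Theorem \ref{thm:sequence} to this list.

Given $A\in T$, let $A_m$ be a nearest point of $T_m$ and put $d_m=\|A-A_m\|$. Then
$A_0=0$ and $A_m\to A$, so
\[
\|\Psi(A)\|\le\sum_{m\ge1}\|\Psi(A_m-A_{m-1})\|
\le\frac{112}{\sqrt r}\sum_{m\ge1}2^{m/2}(d_m+d_{m-1})
\le\frac{112(1+\sqrt2)}{\sqrt r}\sum_{m\ge0}2^{m/2}d_m .
\]
The last expression is at most $300\,\gamma(T)/\sqrt r$.
\end{proof}

For comparison, paving an Auerbach basis of $E$ with error $\epsilon/d$ by the theorem
of \cite{RS17} uses $O(d^3\epsilon^{-2})$ unitaries.

\section{Concluding remarks}

We first prove the lower bound quoted in the introduction. We then note that only the
number of matrices meeting each coordinate matters, and we list some questions that
are left open.

\subsection{Tightness of bounds}

The lower bound allows arbitrary diagonal unitaries and arbitrary weights. Its first
half adapts the conference matrix example of \cite{CEKP07}. Its second half is Alon's
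argument \cite{Alo09} for matrices that are entrywise close to the identity.

\begin{proposition}\label{prop:lower}
For $k\ge1$ and $0<\epsilon\le1/4$,
\[
D(k,\epsilon)\ge\epsilon^{-2}\max\Big\{1,\ \frac{\log(2k)}{25\log(1/\epsilon)}\Big\}.
\]
\end{proposition}
\begin{proof}
Let $r=D(k,\epsilon)$, and write averages as $A\mapsto G\circ A$. If an $m\times m$
positive semidefinite matrix $F$ has unit diagonal, then the Cauchy--Schwarz
inequality for its nonzero eigenvalues gives
\begin{equation}\label{eq:rank}
\operatorname{rank}(F)\sum_{a,b}|F_{ab}|^2\ge m^2 .
\end{equation}

By Paley's construction, for arbitrarily large $m$ there is a real symmetric
orthogonal $m\times m$ matrix $A$ with zero diagonal and with all other entries equal
to $\pm(m-1)^{-1/2}$. If $\|G\circ A\|\le\epsilon$ and $G$ has rank at most $r$, then
\eqref{eq:rank} gives
\[
\epsilon^2\ge\frac1m\sum_{a,b}|G_{ab}A_{ab}|^2\ge\frac{m/r-1}{m-1}.
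\]
Letting $m\to\infty$, we find that $r\ge\epsilon^{-2}$.

Next let $m$ be the even number in $\{k,k+1\}$. The edges of the complete graph on $m$
vertices split into $m-1\le k$ perfect matchings, whose adjacency matrices are zero
diagonal Hermitian contractions. A common average for them has $|G_{ab}|\le\epsilon$
for all $a\ne b$. Let
\[
p=\Big\lfloor\frac{\log k}{2\log(1/\epsilon)}\Big\rfloor,
\]
so that $m\epsilon^{2p}\ge1$, and suppose that $p\ge1$. The entrywise power
$F=(G_{ab}^p)$ is a Gram matrix of symmetric $p$-tensors over $\C^r$, and
$\sum_{a,b}|F_{ab}|^2\le m+m^2\epsilon^{2p}\le2m^2\epsilon^{2p}$. By \eqref{eq:rank},
\[
\Big(\frac{e(r+p)}p\Big)^p\ge\binom{r+p-1}p\ge\operatorname{rank}(F)\ge\frac{\epsilon^{-2p}}2 .
\]
Hence $r\ge p\,(\epsilon^{-2}/(2e)-1)\ge p\,\epsilon^{-2}/9$. This also holds when
$p=0$. Together with $r\ge\epsilon^{-2}$, it gives $r\ge(p+1)\epsilon^{-2}/10$. Finally,
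\[
\frac{\log(2k)}{\log(1/\epsilon)}\le\frac12+2(p+1)\le\frac52(p+1),
\]
which completes the proof.
\end{proof}

In particular, neither the factor $\sqrt{\log(j+1)}$ nor the factor $r^{-1/2}$ in
Theorem \ref{thm:sequence} can be replaced by one of smaller order. The additive term
in Theorem \ref{thm:vectors} also has the right order. Take $n=1$, and let the
$V_{1j}$ be the $k=2^r$ row vectors with entries $\pm r^{-1/2}$, so that $\delta_j=1$.
For every $w$, one of them has $|V_{1j}w|=\sqrt{\log_2k}$.

\subsection{Families with bounded overlap}

Theorem \ref{thm:main} holds for any countable family of zero diagonal Hermitian
contractions in $M_n(\C)$, provided that for each $i$ at most $k$ of them have a
nonzero $i$th row. To see this, let $S_j$ be the set of indices of the nonzero rows of
$A^{(j)}$. In the proof of Proposition \ref{prop:onesided}, replace $I+A^{(j)}$ by
$P_{S_j}+A^{(j)}$. Then $V_{ij}=0$ for $i\notin S_j$, so at most $2k$ of the matrices
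$\pm A^{(j)}$ contribute to each $\theta_i$. The rest of the proof is unchanged.

\subsection{Remaining questions}

Applied to the matchings above, Theorem \ref{thm:main} produces at least $k$ sign
vectors of length $O(\epsilon^{-2}\log 2k)$ whose normalized inner products are at most
$\epsilon$ in absolute value. Up to a constant, this is the Gilbert--Varshamov bound
for $\epsilon$-balanced binary codes. So for $k$ large in terms of $\epsilon$, an
improvement of Theorem \ref{thm:main} by an unbounded factor would yield codes of
asymptotically better rate than random ones. We do not know the exact joint order of
$D(k,\epsilon)$.

We also do not know whether $O(\epsilon^{-2}\log 2k)$ unitaries of the form
$U\otimes I_k$ suffice to average a matrix in $M_n(\C)\otimes M_k(\C)$ to its block
diagonal. One step would then be an update of rank $k$, and Proposition
\ref{prop:test} gives an exact test only in rank one. Finally, our proof requires the
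values of mixed characteristic polynomials, so it does not give an efficient algorithm
for finding the signs.

\end{document}
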